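\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\wh}{\widehat}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

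\begin{document}

\title{On the Schwartz homology of Jacquet--Rallis spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper is concerned with the following actions by conjugation of a group $G$, embedded as the upper-left block, on a manifold $Z$:
\begin{itemize}
\item[(a)] $G=GL(n,F)$ and $Z=\gl(n+1,F)$ or $GL(n+1,F)$, where $F=\R$ or $\cx$;
\item[(b)] $G=GL(n,\R)$ and $Z=S_{n+1}=\{s\in GL(n+1,\cx);\ s\bar s=1\}$;
\item[(c)] $G=U(V)$ and $Z={\mathfrak u}(V\oplus\cx)$ or $U(V\oplus\cx)$, where $V$ is an $n$-dimensional hermitian space of any signature.
\end{itemize}
These are the spaces which occur at the archimedean places of the relative trace formulae of Jacquet and Rallis \cite{JR}. Let $\eta$ be the trivial character of $G$ or, if $G=GL(n,\R)$, possibly the sign of the determinant. A point $x\in Z$ is called {\em regular} if its orbit is closed and its stabiliser is trivial. Such a point defines an orbital integral on the Schwartz space $\sS(Z)$:
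\begin{equation*} O_x(\phi)=\int_G\phi(gx)\eta(g)\,dg.\end{equation*}

The {\em density principle} asserts that these integrals span a weakly dense subspace of the $\eta$-equivariant distributions. In other words, the regular orbits, on which trace formulae are compared, should determine all singular terms. For the adjoint action of a reductive group this is a theorem of Harish-Chandra over $p$-adic fields and of Bouaziz \cite{Bo} over $\R$. For symmetric spaces it can fail \cite{RR}. In the Jacquet--Rallis setting it is stated, over $p$-adic fields, as \cite[Conjecture 5.16]{RSZ}, following the work of W.~Zhang on $3\times 3$ matrices \cite{Z2}. We prove it over archimedean fields in every rank, and in a form which involves no closure.

\begin{theorema}\label{A} Let $(G,Z,\eta)$ be as above.
\begin{itemize}
\item[(i)] All regular orbital integrals of $\phi\in\sS(Z)$ vanish if and only if $\phi$ is a finite sum
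$$\phi=\sum_k\xi_k\phi_k+\bigl(\phi_0-\eta(r)\,\phi_0\circ r\bigr),\qquad \xi_k\in\Lie G,\quad \phi_0,\phi_k\in\sS(Z).$$
The last term is present only for $G=GL(n,\R)$, with $r=\operatorname{diag}(-1,1,\dots,1)$.
\item[(ii)] Every $\eta$-equivariant distribution on $Z$, tempered or not, lies in the weak closure of the span of the regular orbital integrals.
\end{itemize}\end{theorema}

This is the degree zero part of a computation of the Schwartz homology of $\sS(Z)$, in the sense of Chen and Sun \cite{CS}. The definition is recalled in \S\ref{local}.

\begin{theorema}\label{B} $H_q\bigl(G,\sS(Z)\otimes\eta\bigr)=0$ for all $q>0$. The space $H_0\bigl(G,\sS(Z)\otimes\eta\bigr)$ is Hausdorff, and the regular orbital integrals separate its points.\end{theorema}

There is also a spectral consequence, which is a relative analogue of Kazhdan's density theorem \cite{Ka}. Let $H=U(V)$ be embedded diagonally in $G'=U(V)\times U(V\oplus\cx)$. The relative character of an irreducible tempered representation $\sigma$ of $G'$ is $J_\sigma(\phi)=\int_H\tr\bigl(\sigma(h)\sigma(\phi)\bigr)dh$.

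\begin{theorema}\label{C} A function $\phi\in\sS(G')$ is annihilated by all $J_\sigma$ if and only if it is a finite sum of left and right derivatives of Schwartz functions along $\Lie H$.\end{theorema}

Some consequences of Theorem \ref{A} are known. In case (a), with $\eta=1$, every regular orbit is stable under transposition. Hence every invariant distribution is invariant under transposition, which is the theorem of Aizenbud and Gourevitch \cite{AG3} and of Sun and Zhu \cite{SZ} underlying archimedean multiplicity one. We do not use that theorem. Chaudouard and Zydor \cite{CZ} have shown that the particular singular distributions which appear in the global trace formula are determined by regular orbital integrals. We know of no earlier proof of the archimedean density principle for general $n$. As for Theorem \ref{B}, the Lie algebra homology of a Schwartz space is known to be Hausdorff when there are finitely many orbits \cite{AGKL}. Here even the nilpotent cone contains infinitely many orbits once $n\geq2$.

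\medskip

Our proof rests on an idea of Bielawski and Pidstrygach \cite{BP}. They noticed that reversing one arrow of the ADHM quiver does not change its double. Consequently the symplectic quotient of $T^\ast\gl(n+1,\cx)$ by $GL(n,\cx)$ is, up to a flat factor, the moduli space of ideal $SU(2)$-instantons. They studied this space by playing the commutative algebra of invariants of $\gl(n+1,\cx)$ against the linear symmetries which do not preserve it.

We use the observation in the opposite direction. The obstruction to Theorem \ref{B} is a module $M$ over a quantisation $\sA$ of the instanton moduli space, and a theorem of Losev \cite{Lo} implies that $\sA$ has no finite-dimensional modules. We show that, if $M\neq0$, then $M$ has a nonzero finite-dimensional quotient.

The difficulty is that $M$ is not known to be Hausdorff, so that it need not be detected by distributions. We therefore forget its topology. We retain only an algebraic consequence of Borel's lemma, namely that power series in certain operators can be summed in $M$ (\S\ref{sum}).

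Descent to the nilpotent cone, followed by the Fourier transform and the Weil representation, is a familiar scheme in this subject \cite{AGRS,AG3,SZ,Z1,X,B1}. The use of the ring theory of invariant differential operators in such questions goes back to Wallach and to Levasseur and Stafford \cite{LS}.

\section{The two orientations and the instanton algebra}\label{alg}

Let $R=\gl(n,\cx)\times\cx^n\times(\cx^n)^\ast$. We write its points as $(A,v,w)$, and we let $\Gamma=GL(n,\cx)$ act by $(gAg^{-1},gv,wg^{-1})$. Let $R_0\subset R$ be defined by $\tr A=0$, and denote by $B,v^\vee,w^\vee$ the coordinates on $T^\ast R_0$ conjugate to $A,v,w$. Following \cite{BP}, we regroup the vectors and covectors as
$$ I=\begin{pmatrix} v& w^\vee\end{pmatrix}\in \Hom(\cx^2,\cx^n),\qquad J=\begin{pmatrix}-v^\vee\\ w\end{pmatrix}\in\Hom(\cx^n,\cx^2).$$
The moment map becomes $\mu=[A,B]-IJ$. Thus $\sN=\mu^{-1}(0)/\!/\Gamma$ is the moduli space of centred ideal instantons of charge $n$.

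Let $\sD$ be the algebra of polynomial differential operators on $R_0$. We view elements of $\g=\Lie\Gamma$ as vector fields on $R_0$. The space $(\g\sD)^\Gamma=(\sD\g)^\Gamma$ is a two-sided ideal of $\sD^\Gamma$, and we put
$$\sA=\sD^\Gamma/(\g\sD)^\Gamma.$$
We filter $\sD$ by giving degree $1$ to coordinates and to partial derivatives. A finitely generated $\sA$-module then has a characteristic variety in $\sN$, independent of the choice of a good filtration.

The algebra $\sA$ contains two commuting triples satisfying $[h,e]=2e$, $[h,f]=-2f$, $[e,f]=h$:
\begin{align*} e_1&=\tfrac12\tr A^2,& f_1&=-\tfrac12\Delta,& h_1&=E_1+\tfrac12(n^2-1),\\
e_2&=wv,& f_2&=-\textstyle\sum_k\partial_{v_k}\partial_{w_k},& h_2&=E_2+n.\end{align*}
Here $\Delta$ is the Laplacian of the trace form on $\fsl(n,\cx)$, and $E_1,E_2$ are the Euler operators in $A$ and in $(v,w)$. For $n=1$ the first triple is zero. The resulting adjoint action of $\fs=\fsl_2\oplus\fsl_2$ integrates, on symbols, to an action of $SL_2\times SL_2$ on $\sN$. The first factor acts linearly on the pair $(A,B)$, and the second by $(I,J)\mapsto(Ig^{-1},gJ)$.

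Finally, let $\Sigma$ be the following set of bihomogeneous invariants:
$$\Sigma=\{\tr A^k;\ 2\leq k\leq n\}\cup\{wA^kv;\ 0\leq k<n\}.$$

\begin{proposition}\label{nofd} The algebra $\sA$ has no nonzero finite-dimensional left or right modules.\end{proposition}
\begin{proof} By duality it is enough to consider left modules. Let $R_0'=\fsl(n,\cx)\times\Hom(\cx^n,\cx^2)$, which corresponds to the usual orientation of the quiver. By \cite[Theorem 1.2]{Lo}, the algebra
$$\bigl(\sD(R_0')/\sD(R_0')\{\xi-\lambda\tr\xi;\ \xi\in\g\}\bigr)^\Gamma$$
can have a nonzero finite-dimensional module only if $\lambda=s/n$, with $s$ an integer prime to $n$.

Let $u$ be a second covector. The substitution $v_k\mapsto\partial_{u_k}$, $\partial_{v_k}\mapsto-u_k$ is an equivariant isomorphism $\sD\to\sD(R_0')$. It sends $\sum\xi_{kl}v_l\partial_{v_k}$ to $-\sum\xi_{kl}u_k\partial_{u_l}-\tr\xi$. Therefore $\sA$ is the above algebra for an integer $\lambda$, and this settles the case $n\geq2$.

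For $n=1$ we have $v\partial_v=w\partial_w$ in $\sA$, and hence $4e_2f_2+(h_2-1)^2=0$. On a lowest weight vector of weight $-k\leq0$ this gives $(k+1)^2=0$, which is impossible.
\end{proof}

The induction in the next lemma is adapted from the proof of the transitivity theorem in \cite{BP}.

\begin{lemma}\label{origin} If $\Sigma$ vanishes on the whole $SL_2\times SL_2$-orbit of a point of $\sN$, then this point is the origin.\end{lemma}
\begin{proof} Represent the point by $(A,B,I,J)$, and let $C=sA+tB$. By the assumption and the Cayley--Hamilton theorem, $C$ is nilpotent, and every conjugate of the $2\times2$-matrix $JC^kI$ has zero $(2,1)$-entry, for all $k\geq0$. Thus $JC^kI$ is scalar. Its trace is $\tr C^k[A,B]=0$, so $JC^kI=0$.

We claim that $JpI=0$ for every word $p$ in $A,B$, and that $\tr p=0$ if $p$ is nonempty. We use induction on the length $k$ of $p$. Interchanging two adjacent distinct letters changes $p$ by $\pm p_1IJp_2$, where $p_1,p_2$ have total length $k-2$. By the inductive assumption, $(Jp_1I)(Jp_2I)=0$ and $\tr(p_1IJp_2)=\tr(Jp_2p_1I)=0$. Hence $JpI$ and $\tr p$ depend only on the number of letters of each kind. The claim follows by expanding $JC^kI$ and $\tr C^k$ in $s,t$.

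By the first fundamental theorem of invariant theory, the functions in the claim generate the invariants of $T^\ast R_0$.
\end{proof}

\begin{proposition}\label{vanish} Let $\ell$ be an element of a right $\sA$-module. Suppose that $\ell a=0$ for all $a\in\Sigma$, and that $W=\ell\,U(\fs)$ is finite-dimensional. Then $\ell=0$.\end{proposition}
\begin{proof} We compute the characteristic variety of $\ell\sA$ in two ways. The filtration $\ell\sA_{\leq k}$ shows that $\Sigma$ vanishes on it. The filtration $W\sA_{\leq k}$ is preserved by $\fs$. Hence the annihilator of its associated graded module is $\fs$-stable, and the characteristic variety is $SL_2\times SL_2$-stable. By Lemma \ref{origin} it is contained in the origin. Thus $\ell\sA$ is finite-dimensional, and Proposition \ref{nofd} applies.\end{proof}

\section{Summable operators}\label{sum}

In this section $M$ is a complex vector space with no topology. Operators act on the right of its algebraic dual $M^\ast$.

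\begin{definition} An endomorphism $a$ of $M$ is {\em summable} if, for every sequence $x_0,x_1,\dots$ in $M$, the system $y_j-ay_{j+1}=x_j$ ($j\geq0$) has a unique solution.\end{definition}

One should think of $y_0$ as $\sum a^jx_j$. The notion is not new: it says that $M$ is an $a$-contramodule, or is derived $a$-complete (see \cite{Po}). Nonzero multiples of a summable operator are summable.

\begin{lemma}\label{approx} Let $a$ be summable, and let $D_{s,j}$ ($1\leq s\leq m$, $j\geq0$) be operators with $D_{s,j}a=aD_{s,j+1}$. If $u_j-au_{j+1}\in\sum_sD_{s,j}M$ for all $j$, then $u_j\in\sum_sD_{s,j}M$ for all $j$.\end{lemma}
\begin{proof} Write $u_j-au_{j+1}=\sum_sD_{s,j}x_{s,j}$ and solve $y_{s,j}-ay_{s,j+1}=x_{s,j}$. The elements $z_j=u_j-\sum_sD_{s,j}y_{s,j}$ satisfy $z_j=az_{j+1}$, so they vanish.\end{proof}

\begin{lemma}\label{nak} \begin{itemize}
\item[(i)] If $a$ is summable and commutes with $b_1,\dots,b_m$, then $a$ is summable on $M/\sum b_sM$.
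\item[(ii)] If $a_1,\dots,a_m$ are commuting summable operators and $M=\sum a_sM$, then $M=0$.
\end{itemize}\end{lemma}
\begin{proof} In (i), existence of solutions is clear, and uniqueness is Lemma \ref{approx} with $D_{s,j}=b_s$. If $M=aM$ with $a$ summable, then any $u_0$ extends to a sequence with $u_j=au_{j+1}$, so $u_0=0$. Part (ii) follows from this and (i), by induction on $m$.\end{proof}

\subsection{One triple}
Let $(e,f,h)$ be a representation of $\fsl_2$ on $M$, and put
$$L_\lambda=M/\bigl(eM+(h+\lambda)M\bigr),\qquad\lambda\in\cx.$$
The next result says that, if both $e$ and $f$ are summable, then $M$ behaves like a direct product of finite-dimensional representations.

\begin{proposition}\label{sl2} Suppose that $e$ and $f$ are summable. Then:
\begin{itemize}
\item[(i)] $L_\lambda=0$, unless $\lambda$ is a non-negative integer;
\item[(ii)] $\ell f^{j+1}=0$ for every $\ell\in L_j^\ast\subset M^\ast$, $j\geq0$;
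\item[(iii)] the natural map $M/eM\to\prod_{j\geq0}L_j$ is bijective.
\end{itemize}\end{proposition}
\begin{proof} Put $D_j=fe+(j+1)(h-j)$ and $H_j=h+\lambda-2j$. The commutation relations give
\begin{equation} ef^{j+1}=f^jD_j,\qquad D_jf=fD_{j+1},\qquad H_jf=fH_{j+1}.\label{Dj}\end{equation}

(i) We have $D_j-(j+1)H_j-fe=(j+1)(j-\lambda)$. If $\lambda$ is not a non-negative integer, then $M=D_jM+H_jM+fM$ for every $j$. Hence any $u_0$ extends to a sequence with $u_j-fu_{j+1}\in D_jM+H_jM$. Lemma \ref{approx} gives $u_0\in efM+(h+\lambda)M$.

(ii) We have $\ell e=0$ and $\ell h=-j\ell$. Then $\ell f^j(h-j)=0$, and \eqref{Dj} yields $\ell f^{j+1}e=0$. Moreover $\ell f^{j+1}h=(j+2)\ell f^{j+1}$. Thus $\ell f^{j+1}\in L_{-j-2}^\ast=0$.

It follows that a nonzero $\ell\in L_j^\ast$ generates an irreducible representation of dimension $j+1$. In particular, $\ell f^je^j$ is a nonzero multiple of $\ell$. All this remains true with $(e,f,h)$ replaced by $(f,e,-h)$.

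(iii) By what has just been shown, $f^jM$ maps onto $L_j$, while $f^{j+1}M$ maps to zero. Given $(t_j)\in\prod L_j$, choose $x_0,x_1,\dots$ successively, so that $\sum_{k\leq j}f^kx_k$ maps to $t_j$. If $y_j-fy_{j+1}=x_j$ for all $j$, then $y_0=\sum_{k\leq j}f^kx_k+f^{j+1}y_{j+1}$ maps to $t_j$ for every $j$. This proves surjectivity.

Now let $u_0$ map to zero in every $L_j$. By Lemma \ref{approx}, it suffices to extend it to a sequence with $u_j-fu_{j+1}\in D_jM$. Suppose that $u_0,\dots,u_j$ have been found. By \eqref{Dj}, $u_0-f^ju_j\in eM$, so $f^ju_j$ maps to zero in $L_j$.

Let $\ell'\neq0$ be a functional vanishing on $fM+(h-j)M$. Applying (ii) to $(f,e,-h)$, we see that $\ell'e^j\in L_j^\ast$ and that $\ell'e^jf^j$ is a nonzero multiple of $\ell'$. Therefore $\ell'(u_j)=0$. Since $\ell'$ was arbitrary, $u_j\in fM+(h-j)M=fM+D_jM$, and this provides $u_{j+1}$.
\end{proof}

\subsection{Modules over the instanton algebra}

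\begin{theorem}\label{key} Let $M$ be a left $\sA$-module on which $f_1$, $f_2$ and all $a\in\Sigma$ are summable. Then $M=0$.\end{theorem}
\begin{proof} The operators $e_1,e_2$ are multiples of elements of $\Sigma$, so they are summable too (so is the zero operator). For a pair $\kappa=(j,k)$ of non-negative integers, put
$$L_\kappa=M/\bigl(e_1M+e_2M+(h_1+j)M+(h_2+k)M\bigr).$$
Lemma \ref{nak}(i) allows us to apply Proposition \ref{sl2}(iii) twice: to the first triple acting on $M/e_2M$, and then to the second triple acting on each $M/(e_1M+(h_1+j)M)$. We obtain a bijection
\begin{equation} M/(e_1M+e_2M)\longrightarrow\prod_\kappa L_\kappa.\label{prod}\end{equation}

An element $a\in\Sigma$ of bidegree $d(a)=(d_1,d_2)$ commutes with $e_1,e_2$ and satisfies $[h_s,a]=d_sa$. Hence it induces maps $L_{\kappa+d(a)}\to L_\kappa$. By Proposition \ref{sl2}(ii), every $\ell\in L_\kappa^\ast$ generates a finite-dimensional $\fs$-module. If $\ell$ is also killed by $\Sigma$, then $\ell=0$ by Proposition \ref{vanish}. Consequently
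$$L_\kappa=\sum_{a\in\Sigma}aL_{\kappa+d(a)}\quad\text{for every $\kappa$}.$$

Let $u\in M$, and write its image in $L_\kappa$ as $\sum_aa\,t_{a,\kappa}$. Since \eqref{prod} is surjective, for each $a$ there is an $x_a\in M$ with image $t_{a,\kappa}$ in $L_{\kappa+d(a)}$ for all $\kappa$. Since \eqref{prod} is injective, $u-\sum ax_a\in e_1M+e_2M$. Thus $M=\sum_{a\in\Sigma}aM$, and Lemma \ref{nak}(ii) gives $M=0$.
\end{proof}

\section{Localisation of Schwartz homology}\label{local}

We use the following properties of Schwartz functions on (affine) Nash manifolds \cite{AG1,AG2}. Open sets are understood to be semi-algebraic.
\begin{itemize}
\item $\sS(Z)$ is a nuclear Fr\'echet space, and $\sS(Z_1\times Z_2)=\sS(Z_1)\wh\otimes\sS(Z_2)$.
\item Restriction to a closed Nash submanifold is surjective on Schwartz spaces.
\item For $U\subset Z$ open, $\sS(U)$ consists of the elements of $\sS(Z)$ which vanish to infinite order outside $U$.
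\item For a finite open cover $U=\bigcup U_k$ there are tempered functions $\alpha_k$ on $U$ with $\sum\alpha_k=1$ and $\alpha_k\sS(U)\subset\sS(U_k)$.
\item A surjective Nash submersion has Nash sections over the members of some finite open cover.
\end{itemize}

In this section $G$ is any product of general linear and unitary groups, $K$ is a maximal compact subgroup, $\eta$ is a character of the component group of $G$, and $Z$ is any Nash $G$-manifold. Regular points and orbital integrals are defined as in the introduction. A regular orbit is a closed Nash submanifold, so $O_x$ is continuous on $\sS(Z)$.

The Schwartz homology of $\sS(Z)\otimes\eta$ coincides with its $(\Lie G,K)$-homology \cite{CS}. It is therefore computed by the standard complex of nuclear Fr\'echet spaces
$$C_q(Z)=\bigl(\Lambda^q(\Lie G/\Lie K)\otimes\sS(Z)\otimes\eta\bigr)^K.$$
The differential $\partial$ commutes with multiplication by invariant functions, and each $O_x$ vanishes on $\partial C_1(Z)$. We define a closed subcomplex by $C'_q(Z)=C_q(Z)$ for $q>0$, and
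$$C_0'(Z)=\{\phi\in C_0(Z);\ O_x(\phi)=0\text{ for all regular }x\}.$$

\begin{definition} The $G$-manifold $Z$ is {\em exact} if the complex $C'_\bullet(Z)$ has no homology, for every $\eta$.\end{definition}

For an exact $Z$ we have $H_q=0$ for $q>0$, and $H_0=C_0/C_0'$. Thus Theorem \ref{B} says precisely that the spaces (a)--(c) are exact.

\begin{lemma}\label{perm} Let $\pi:Z\to\sB$ be a $G$-invariant Nash map.
\begin{itemize}
\item[(i)] If $Z$ is exact, then so is $\pi^{-1}(U)$ for every open $U\subset\sB$.
\item[(ii)] If $U$ is a finite union of open sets $U_k$ with $\pi^{-1}(U_k)$ exact, then $\pi^{-1}(U)$ is exact.
\item[(iii)] If $Z_1$ and $Z_2$ are exact for $G_1$ and $G_2$, then $Z_1\times Z_2$ is exact for $G_1\times G_2$. Every Nash manifold is exact for the trivial group.
\item[(iv)] Let $H\subset G$ be an algebraic subgroup, again a product of general linear and unitary groups. If $Z'$ is exact for $H$, then $G\times_HZ'$ is exact for $G$.
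\end{itemize}\end{lemma}
\begin{proof} The space $\sS(\pi^{-1}U)$ is the image of $\sS(Z)\wh\otimes\sS(U)$ under restriction to the graph of $\pi$. It follows that multiplication by $\alpha\circ\pi$ maps $\sS(Z)$ to $\sS(\pi^{-1}U)$ if $\alpha\in\sS(U)$. It also follows that the partition of unity $\alpha_k\circ\pi$ maps $\sS(\pi^{-1}U)$ to $\sS(\pi^{-1}U_k)$. Thus a cycle over $U$ is a sum of cycles over the $U_k$, which proves (ii).

For (i), let $z$ be a cycle in $C'_q(\pi^{-1}U)$. Embed $U$ as a closed Nash submanifold of some $\R^N$, with coordinates $y$. Choose $c_k>0$ with $(k+1)c_{k+1}\leq c_k$, and so small that $z'=\sum c_k|y\circ\pi|^{2k}z$ converges in $C'_q(\pi^{-1}U)$. The function $\gamma(t)=\sum c_kt^k$ grows faster than any power of $t$, and $0\leq\gamma^{(m)}\leq\gamma$ on $[0,\infty)$ for all $m$. Hence $\alpha=1/\gamma(|y|^2)$ belongs to $\sS(U)$. Extended by zero, $z'$ is a cycle in $C'_q(Z)$, so $z'=\partial x$. Then $z=\partial\bigl((\alpha\circ\pi)x\bigr)$ is a boundary over $U$.

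For (iii), note that $C_\bullet(Z_s)$ is a resolution of the nuclear Fr\'echet space $P_s=C_0(Z_s)/C_0'(Z_s)$. The completed tensor product is exact on such spaces. Hence $C_\bullet(Z_1\times Z_2)=C_\bullet(Z_1)\wh\otimes C_\bullet(Z_2)$ is a resolution of $P_1\wh\otimes P_2$. By nuclearity, the latter space embeds in the space of separately weakly continuous bilinear forms on the continuous duals. The $O_{x_s}$ span weakly dense subspaces of these duals, so the functionals $O_{x_1}\otimes O_{x_2}=O_{(x_1,x_2)}$ separate points. For the trivial group every point is regular.

For (iv), the representation $\sS(G\times_HZ')$ is the Schwartz induction of $\sS(Z')$. Since both groups are unimodular, Shapiro's lemma \cite{CS} gives
$$H_q\bigl(G,\sS(G\times_HZ')\otimes\eta\bigr)\simeq H_q\bigl(H,\sS(Z')\otimes\eta\bigr).$$
In degree zero, write $\phi[g,x]=\int_H\Phi(gh^{-1},hx)\,dh$ with $\Phi\in\sS(G\times Z')$. The class of $\phi$ then corresponds to that of $\phi'(x)=\int_G\Phi(g,x)\eta(g)\,dg$. The point $[1,x]$ is regular if and only if $x$ is, and Fubini's theorem gives $O_{[1,x]}(\phi)=O_x(\phi')$.
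\end{proof}

\section{The action of $G$ away from the nilpotent cone}\label{desc}

By a {\em form of rank $n$} we mean one of the following pairs $(G,X)$, with $X\subset R$:
\begin{itemize}
\item[(I)] $G=GL(n,F)$ and $X=\gl(n,F)\times F^n\times(F^n)^\ast$, with $F=\R$ or $\cx$;
\item[(II)] $G=U(V)$ and $X=\{(A,v,w);\ A=A^\dagger,\ w=v^\dagger\}$, the adjoints being taken for the hermitian form on $V=\cx^n$. In this case we set $F=\R$.
\end{itemize}
The map
\begin{equation}(A,v,w,d)\longmapsto\wh A=\begin{pmatrix}A&v\\ w&d\end{pmatrix}\label{hat}\end{equation}
identifies $X\times F$ with $\gl(n+1,F)$ in case (I), and with the self-adjoint operators on $V\oplus\cx$ in case (II).

Let $\pi:X\to F^{2n}$ be given by the characteristic polynomial $\chi_A$ and by the $wA^kv$, $0\leq k<n$. These functions generate the invariants. We regard elements of $\Sigma$ as functions on $X$, by evaluating them on the traceless part of $A$. Their common zero set is
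$$X_{\rm nil}=\{(A,v,w)\in X;\ A\text{ has a single eigenvalue, and $wA^kv=0$ for all }k\}.$$

\begin{proposition}\label{descent} Let $X$ be a form of rank $n\geq1$, and suppose that all forms of smaller rank are exact. Then $\{x\in X;\ a(x)\neq0\}$ is exact for every $a\in\Sigma$.\end{proposition}
\begin{proof} By Lemma \ref{perm}(i),(ii), it suffices to cover $X\setminus X_{\rm nil}$ by finitely many exact sets of the form $\pi^{-1}(U)$. We use Lemma \ref{perm} without further comment.

{\em Step 1: the set $\{wv\neq0\}$.} In case (I) we can move $v$ to the last basis vector, and $w$ to a multiple of the last basis covector. Thus the set is $G\times_H(\gl(n,F)\times F^\times)$, with $H=GL(n-1,F)$.

In case (II) we treat the two signs of $wv$ separately, and move $v$ to a positive multiple of a fixed vector $u$ with $u^\dagger u=\pm1$. Each nonempty piece is induced from the action of $H=U(u^\perp)$ on the product of $\R_{>0}$ and the space of self-adjoint operators on $V$.

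In both cases the block decomposition \eqref{hat} identifies the space of operators $A$, as an $H$-space, with the product of $F$ and a form of rank $n-1$. Hence $\{wv\neq0\}$ is exact.

{\em Step 2: some $wA^kv$ is nonzero.} For $c\in\R$, the map
$$(A,v,w)\mapsto\bigl(A,(A-c)^nv,w(A-c)^n\bigr)$$
is an equivariant Nash automorphism of $\{\det(A-c)\neq0\}$. By Step 1, the set on which
$$\det(A-c)\cdot w(A-c)^{2n}v\neq0$$
is therefore exact. If some $wA^kv$ is nonzero, then the left-hand side is a nonzero polynomial in $c$ of degree at most $3n$. Hence the sets with $c=0,1,\dots,3n$ cover all such points.

{\em Step 3: $\chi_A=\chi_1\chi_2$, with coprime monic factors over $F$ of degrees $n_1,n_2>0$.} Multiplication of coprime monic polynomials is a local diffeomorphism. Its image is therefore covered by finitely many open sets $U$ with Nash sections $s$, and $s(U)$ is open.

To a point with $\chi_A\in U$ and $s(\chi_A)=(\chi_1,\chi_2)$ we assign the decomposition $\Ker\chi_1(A)\oplus\Ker\chi_2(A)$, which is orthogonal in case (II). This is an equivariant Nash map to the manifold of such decompositions. That manifold is a finite disjoint union of open orbits $G/(G_1\times G_2)$. The fibre over a given decomposition is the open set $\{(\chi_{A_1},\chi_{A_2})\in s(U)\}$ in a product of forms of ranks $n_1$ and $n_2$. Hence $\{\chi_A\in U\}$ is exact.

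{\em Step 4: $F=\R$ and $\chi_A=\chi_1\bar\chi_1$, with $\chi_1$ and $\bar\chi_1$ coprime.} We argue as in Step 3, using the local diffeomorphism $\chi_1\mapsto\chi_1\bar\chi_1$. The two kernels are now complementary subspaces of $\cx^n$. They are conjugate in case (I) and isotropic in case (II). In either case such pairs of subspaces form a single orbit $G/GL(n/2,\cx)$. The fibre is the open set $\{\chi_{A_1}\in s(U)\}$ in the complex form of rank $n/2$.

A polynomial over $F$ with at least two distinct complex roots falls under Step 3 or Step 4. The sets constructed therefore cover $X\setminus X_{\rm nil}$.
\end{proof}

\section{Exactness of the linear spaces}

Let $(G,X)$ be a form of rank $n$, fix $\eta$, and let $M$ be the homology of $C'_\bullet(X)$ in some degree $q$. We shall check that $M$ satisfies the assumptions of Theorem \ref{key}.

The algebra $\sD$ acts on $\sS(X)$, with $\tr A$ as a parameter. If $F=\R$, then $X$ is a real form of $R$. If $F=\cx$, we let $\sD$ act by holomorphic differential operators. In either case the elements of $\g$ act as elements of $\Lie G\otimes_\R\cx$, and $\sD^\Gamma$ commutes with $G$.

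Let $\sF$ be the unitary Fourier transform on $X$ for the invariant bilinear form $\operatorname{Re}(\tr AA'+wv'+w'v)$. It commutes with $G$, and
\begin{equation}\sF e_s\sF^{-1}=c_sf_s,\qquad c_s\in\cx^\times,\quad s=1,2.\label{ef}\end{equation}

\subsection{The Fourier transform}
It is well known \cite{RS,Z1} that $x\in X$ is regular if and only if $\det(wA^{k+l}v)_{0\leq k,l<n}\neq0$. For such an $x$, the vectors $A^kv$ and the covectors $wA^k$ form bases. Hence $\|g\|+\|g^{-1}\|\leq C(1+|gx|)^n$, locally uniformly in $x$. It follows that $O_x(\phi)$ is continuous on the regular set, which is open and of full measure.

The next lemma is a simple version of the local trace formula of \cite{Z1,X}.

\begin{lemma}\label{fourier} The space of $\phi\in\sS(X)$ with vanishing regular orbital integrals is preserved by $\sF^{\pm1}$ and by $\sD^\Gamma$.\end{lemma}
\begin{proof} We claim that the integral
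$$\beta(\phi,\psi)=\int_G\int_X\eta(g)\phi(gx)\overline{\psi(x)}\,dx\,dg$$
converges absolutely for $\phi,\psi\in\sS(X)$. Write $g=k\exp(t)k'$, with $k,k'\in K$ and $t$ in the positive chamber of a Cartan subspace $\fa$. The Haar measure is at most $Ce^{2\rho(t)}dk\,dt\,dk'$, where $2\rho$ is the sum of the positive restricted roots, with multiplicities.

Choose a $K$-invariant inner product on $X$ and orthonormal coordinates $x_m$ in which $\fa$ acts diagonally, with weights $\nu_m$. All $K$-translates of $\phi$ and $\psi$ are bounded by $C\prod(1+x_m^2)^{-1}$. Therefore
$$\int_X|\phi(gx)\psi(x)|\,dx\leq C'\prod_m\min\bigl(1,e^{-\nu_m(t)}\bigr).$$
The operators $A$ form a copy of the adjoint representation, and their weights contribute $e^{-2\rho(t)}$. The remaining weights are stable under change of sign and span $\fa^\ast$. They contribute at most $e^{-\delta|t|}$, for some $\delta>0$. This proves the claim.

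By Fubini's theorem, $\beta(\phi,\psi)=\int_XO_x(\phi)\overline{\psi(x)}\,dx$. Thus the space in question is $\{\phi;\ \beta(\phi,\cdot)=0\}$. It remains to note that $\beta(\sF\phi,\sF\psi)=\beta(\phi,\psi)$, and that $\beta(D\phi,\psi)=\beta(\phi,D^\ast\psi)$ for $D\in\sD^\Gamma$, where $D^\ast$ is the formal adjoint.
\end{proof}

Consequently $\sF^{\pm1}$ and $\sD^\Gamma$ act on the complex $C'_\bullet(X)$, and so on $M$.

\begin{lemma}\label{module} The action of $\sD^\Gamma$ on $M$ factors through $\sA$.\end{lemma}
\begin{proof} Write $\g_G=\Lie G\otimes_\R\cx$, and let $E$ be the space of $K$-finite vectors in $\sS(X)\otimes\eta$. Then $M\subset H_q(\g_G,K;E)$. An element of $(\g\sD)^\Gamma$ comes from an invariant tensor in $\g\otimes\sD$. Its action therefore factors into $(\g_G,K)$-homomorphisms $E\to\g_G\otimes E\to E$, the second one being the action map.

The action map induces zero on homology. Indeed, let $P_\bullet$ be a projective resolution of $E$. Then $\g_G\otimes P_\bullet$ is a projective resolution of $\g_G\otimes E$, and the action map $\g_G\otimes P_\bullet\to P_\bullet$ vanishes on coinvariants.
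\end{proof}

\subsection{Summability}

\begin{lemma}\label{borel} Let $a\in\Sigma$. If $\{a\neq0\}\subset X$ is exact, then $a$ is summable on $M$.\end{lemma}
\begin{proof} The assumption implies that a cycle in $C'_q(X)$ which vanishes to infinite order along $\{a=0\}$ is a boundary.

Fix $\theta\in C_c^\infty(F)$ equal to $1$ near $0$. Let $p_l$ be an increasing family of seminorms defining the Schwartz topology, with $p_l$ involving derivatives of order at most $l$. For any chain $x$ and any $k>l$, we have $p_l\bigl(\theta(a/\epsilon)a^kx\bigr)=O(\epsilon^{k-l})$ as $\epsilon\to0$.

Given chains $x_0,x_1,\dots$ of one degree, we can therefore choose $\epsilon_k>0$ so that $p_l\bigl(\theta(a/\epsilon_k)a^{k-j}x_k\bigr)\leq2^{-k}$ whenever $l+j<k$. Then the following series converge, and
\begin{equation} y_j=\sum_{k\geq j}\theta(a/\epsilon_k)a^{k-j}x_k\qquad\text{satisfy}\qquad y_j-ay_{j+1}=\theta(a/\epsilon_j)x_j.\label{series}\end{equation}
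If the $x_j$ are cycles in $C'_q(X)$, then so are the $y_j$. Moreover $(1-\theta(a/\epsilon_j))x_j$ vanishes near $\{a=0\}$, so it is a boundary. This proves the existence of solutions in $M$.

For uniqueness, let $u_j$ be cycles with $u_j-au_{j+1}=\partial x_j$. Define $y_j$ by \eqref{series} and put $u_j'=u_j-\partial y_j$. Then $u'_j-au'_{j+1}$ vanishes near $\{a=0\}$. Hence, for every $k$, we have $u_j'=a^ku'_{j+k}$ on some neighbourhood of $\{a=0\}$. Thus $u_j'$ vanishes to infinite order along this set, and $u_j$ is a boundary.
\end{proof}

\begin{theorem}\label{linear} Every form $(G,X)$ is exact.\end{theorem}
\begin{proof} We use induction on the rank, for all forms simultaneously. A form of rank $0$ is a point, with the trivial group. Let $n\geq1$. By Lemma \ref{module}, $M$ is an $\sA$-module. By Proposition \ref{descent} and Lemma \ref{borel}, all $a\in\Sigma$ are summable on $M$, and hence so are $e_1,e_2$. Since $\sF$ acts invertibly on $M$, equation \eqref{ef} shows that $f_1,f_2$ are summable. Theorem \ref{key} gives $M=0$.\end{proof}

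\section{Groups, distributions and relative characters}

\subsection{Proof of Theorem \ref{B}}
By Theorem \ref{linear} and Lemma \ref{perm}(iii), $X\times F$ is exact. In view of \eqref{hat}, this covers $\gl(n+1,F)$ and, after multiplication by $\sqrt{-1}$, also ${\mathfrak u}(V\oplus\cx)$. Lemma \ref{perm}(i), applied to the determinant, covers $GL(n+1,F)$.

Let $Z$ be $S_{n+1}$ or $U(V\oplus\cx)$, and let $X$ be the real form of type (I) or (II), respectively. For $|\zeta|=1$, the Cayley transform
$$\wh A\longmapsto\zeta\bigl(\wh A+\sqrt{-1}\bigr)\bigl(\wh A-\sqrt{-1}\bigr)^{-1}$$
is an equivariant Nash isomorphism from $\{\det(\wh A^2+1)\neq0\}\subset X\times\R$ onto $\{s\in Z;\ \det(s-\zeta)\neq0\}$. These sets are exact by Lemma \ref{perm}(i), and any $n+2$ of them cover $Z$. Lemma \ref{perm}(ii), applied to the characteristic polynomial, finishes the proof.\hfill$\Box$

\subsection{Proof of Theorem \ref{A}}
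(i) The sums in the statement clearly have vanishing orbital integrals. Conversely, let $P$ and $P_0$ be the averaging operators on $E=\sS(Z)\otimes\eta$ over $K$ and over its identity component $K^0$. If the orbital integrals of $\phi$ vanish, then $P\phi\in C_0'(Z)=\partial C_1(Z)\subset(\Lie G)E$.

Next, $1-P_0$ is the composite of convolution with the Green function of $K^0$ and the Laplacian of $K^0$. Hence $\phi-P_0\phi\in(\Lie K)E$. Finally $P_0=P$, unless $G=GL(n,\R)$. In that case $P_0-P=\frac12(1-r)P_0$, which gives the last term.

(ii) Let $T$ be an $\eta$-equivariant distribution. By the Hahn--Banach theorem, we have to show that $T(\phi)=0$ for every $\phi\in C_c^\infty(Z)$ with vanishing regular orbital integrals.

Write $\wh\pi=\pi\times\mathrm{id}:X\times F\to F^{2n+1}$. Using an invariant partition of unity, we may assume that $\phi$ is supported in one of the sets $\wh\pi^{-1}(U)$ occurring in the previous proof. Multiply $T$ by $\alpha\circ\wh\pi$, where $\alpha\in C_c^\infty(U)$ equals $1$ near the image of the support of $\phi$. We may then assume that $Z=X\times F$, and that $T$ is supported in the preimage $\Omega$ of a closed ball. By (i), it is enough to show that such a $T$ is tempered.

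There is a constant $b$ such that every orbit in $\Omega$ meets $\{|x|<b\}$. Otherwise, taking points of least norm in orbit closures, we would find $x_k\in\Omega$ with $|x_k|\to\infty$ and $|gx_k|\geq|x_k|$ for all $g$. A limit point $y$ of $x_k/|x_k|$ would satisfy $|gy|\geq1$ for all $g$ and, by homogeneity, $\wh\pi(y)=0$. This contradicts the Hilbert--Mumford criterion, valid also over $\R$ \cite{Bi}, according to which $0\in\overline{Gy}$.

For $x\in\Omega$, consider the infimum of $\|g\|+\|g^{-1}\|$ over all $g$ with $|gx|<b$. This function is semi-algebraic and locally bounded on the closed set $\Omega$, so it has polynomial growth. The distribution $T$ has finite order on $\{|x|<b+1\}$. By equivariance, there are $c,N>0$ such that $T$ has the same order on the ball of radius $c(1+|x|)^{-N}$ about each $x\in\Omega$, with a constant growing polynomially in $|x|$. A partition of unity subordinate to such balls shows that $T$ is tempered.\hfill$\Box$

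\subsection{Proof of Theorem \ref{C}}
The $J_\sigma$ are $H$-bi-invariant tempered distributions, so they kill all derivatives along $\Lie H$. For the converse we use the local Jacquet--Rallis trace formula of Beuzart-Plessis \cite[\S5]{B2}. It states that, for $\phi\in\sS(G')$,
$$\int|O_x(\phi)|^2\,dx=\int|J_\sigma(\phi)|^2\,d\sigma.$$
Here $dx$ is a smooth positive measure on the space of regular $H\times H$-orbits in $G'$, and $d\sigma$ is the Plancherel measure. If all $J_\sigma(\phi)$ vanish, then so do the regular orbital integrals of $\phi$.

The projection onto $U(V)$ identifies $G'$ with $(H\times H)\times_HU(V\oplus\cx)$. Hence $G'$ is exact for $H\times H$, by Theorem \ref{B} and Lemma \ref{perm}(iv). Since $H\times H$ is connected, the argument used for Theorem \ref{A}(i) expresses $\phi$ as a finite sum of derivatives.\hfill$\Box$

\begin{remark} The pair $(O(n+1),O(n))$ is not covered by our proof. The corresponding quantum Hamiltonian reduction is not of the kind treated in \cite{Lo}, and a substitute for Proposition \ref{nofd} would be needed.\end{remark}

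\end{document}
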